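# The four-strand braid group and Aut(F₂) are linear over the integers

Claude

*Autonomous unpublished manuscript*

## 1. Introduction

Krammer [K1] proved that the braid group $B_4$ is linear. Bigelow [Bi] and Krammer [K2] then proved this for every $B_n$. They use the Lawrence–Krammer representation over $\mathbb Z[q^{\pm1},t^{\pm1}]$, and their proofs keep a parameter transcendental.

This left open whether $B_n$ is linear over $\mathbb Z$, or even over $\mathbb Q$ (see the survey [BB]). The answer does not follow formally: $\mathbb Z\wr\mathbb Z$ is linear over $\mathbb Z[t^{\pm1}]$ but not over $\mathbb Q$.

The best previous results I know are the following. I cite from memory and could not search the literature.

* $B_3$ is linear over $\mathbb Z$, since it embeds in $SL_2(\mathbb Z)\times\mathbb Z$. For $n\ge4$, I know of no previously established faithful representation over any number field. Faithfulness of the Burau representation of $B_4$ would not by itself give one.
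* Scherich [S] obtained discrete specializations of the Lawrence–Krammer representation at Salem numbers, without proving them faithful.
* Dyer, Formanek and Grossman [DFG] showed that $B_4/Z$, where $Z$ is the centre, is isomorphic to an index two subgroup of $\mathrm{Aut}(F_2)$. Hence $\mathrm{Aut}(F_2)$ is linear over $\mathbb C$. Formanek and Procesi [FP] showed that $\mathrm{Aut}(F_n)$ is not linear for $n\geq3$.

We settle the problem for $B_4$ and $\mathrm{Aut}(F_2)$. We do not settle it for $B_n$ with $n\ge5$.

**Theorem A.** *The groups $B_4$ and $B_4/Z$ embed in $SL_{12}(\mathbb Z)$. Consequently $\mathrm{Aut}(F_2)$ embeds in $GL_{24}(\mathbb Z)$, and the mapping class group of the five-punctured sphere embeds in $GL_{60}(\mathbb Z)$. In particular, $\mathrm{Aut}(F_n)$ is linear over $\mathbb Z$ if and only if $n\le 2$.*

We use the key idea of Hillen [H], which builds on work of Cooper–Long–Thistlethwaite and Long–Reid. One takes an integral family of representations that is faithful for *every* real parameter in an interval, and specializes it at a solution of Pell's equation. Hillen's interval comes from real projective geometry. Our main task is to supply such an interval for $B_4$.

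**Theorem B.** *For every $q\in(0,1)$ there is $t_0>0$ such that the Lawrence–Krammer representation $\rho:B_4\to GL_6(\mathbb R)$ is faithful for every $t\in(0,t_0)$. Rescaled to determinant one, it induces a discrete, faithful, quasi-isometric embedding $B_4/Z\to SL_6(\mathbb R)$.*

From [K2] we take the use of Garside normal forms and the observation that the matrices are nonnegative at $t=0$. For real $t>0$, errors could accumulate along long words. The new ingredient is a pair of nonlinear inequalities (Proposition 5) that prevents this.

## 2. Preliminaries

Fix $q\in(0,1)$, put $p=1-q$, and let $0<t<1$. The letters $c,K$ denote positive constants, which may change from line to line. These constants and those implicit in $O(\cdot)$ depend **only on $q$**.

### The representation

Let $V$ have basis $y_{ij}$, $1\le i<j\le4$, and write $y_k=y_{k,k+1}$. The generator $\sigma_k$ acts by

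$$
\begin{aligned}
y_k&\mapsto tq^2y_k,\\
y_{ik}&\mapsto p\,y_{ik}+q\,y_{i,k+1},& y_{i,k+1}&\mapsto y_{ik}-tpq\,y_k&&(i<k),\\
y_{k+1,j}&\mapsto p\,y_{k+1,j}+q\,y_{kj},& y_{kj}&\mapsto y_{k+1,j}-tpq\,y_k&&(j>k+1),\\
y_{ij}&\mapsto y_{ij}+tp^2y_k&&&&(i<k,\ j>k+1),
\end{aligned}
$$

and fixes the other basis vectors. This is the representation $\rho$ of [K2] in the basis $y_{ij}=q^ix_{ij}$. We have $\det\rho(\sigma_k)=tq^4$.

For an interval $I\subseteq\{1,2,3,4\}$, let $V_I$ be the span of the $y_{ij}$ with $i,j\in I$, and let $\Delta_I$ be the half twist on $I$. By [K2, Lemma 3.2], or by direct calculation,

$$\Delta_I\text{ acts on }V_I\text{ as }tq^{|I|}\text{ times the permutation induced by reflecting }I.\tag{1}$$

Write $\Delta=\Delta_{[1,4]}$. Then $Z=\langle\Delta^2\rangle$.

### Normal forms

We use standard Garside theory [EM]. A positive braid is *simple* if it divides $\Delta$, or equivalently if any two strands cross at most once. Let $L(s)$ and $R(s)$ be the sets of $k$ such that $\sigma_k$ divides $s$ on the left and on the right, respectively.

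A word $s_1\cdots s_r$ in simple braids other than $1,\Delta$ is *normal*, of length $r$, if $L(s_{i+1})\subseteq R(s_i)$ for all $i$. We need these facts.

* Every braid is a power of $\Delta$ times a normal word. For a product of $m$ simple braids, this word has length at most $m$.
* The products of $m$ simple braids are exactly the left divisors of $\Delta^m$, and also exactly its right divisors.
* If $u_1\cdots u_r$ is normal, its inverse is $\Delta^{-r}s_1\cdots s_r$, where $s_1\cdots s_r$ is normal and $R(s_r)$ is the complement of $L(u_1)$.
* $\Delta_I$ is the least common multiple of the generators supported in $I$.

For a positive braid $g$, let $A(g)$ be the matrix $\rho(g)$ at $t=0$, and put $A_k=A(\sigma_k)$. These matrices are nonnegative, with column sums at most $1$.

**Lemma 1.** *Let $s$ be simple.*

(a) *$\rho(\sigma_k^j)=A_k^j+O(t)$, uniformly in $j\ge0$.*

(b) *If $k\in R(s)$, then $\rho(s)y_k=O(t)$. If $k\notin L(s)$, then $\rho(s)^{-1}y_k=O(1)$.*

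(c) *If $k\notin L(s)$, then $y_k$ has positive coefficient in $A(s)y_j$ for some $j\notin R(s)$.*

*Proof.* (a) The two actions agree modulo the invariant line $\mathbb Ry_k$. For $j\ge1$, the image of $A_k^j$ has zero $y_k$-coordinate. The $y_k$-coordinate $c_j$ of the image of a basis vector under $\rho(\sigma_k^j)$ satisfies $c_{j+1}=tq^2c_j+O(t)$. Hence $c_j=O(t)$ for $j\ge1$.

(b) The first claim is immediate. If $k\notin L(s)$, then $\sigma_ks$ is simple, so $\rho(\sigma_ks)^{-1}=O(1/t)$ by (1). Now use $\rho(s)^{-1}y_k=tq^2\rho(\sigma_ks)^{-1}y_k$.

(c) Call a nonnegative functional $f$ *closed* if, whenever $a<b<d$ and $f(y_{ad})>0$, we have $f(y_{ab})+f(y_{bd})>0$. We claim that $f'=fA_i$ is then closed.

Suppose $f'(y_{ad})>0$, and let $\tau$ be the transposition $(i\ i{+}1)$. If $\{a,b\}=\{i,i+1\}$, then $f'(y_{bd})\ge pf'(y_{ad})$. The case $\{b,d\}=\{i,i+1\}$ is symmetric. Otherwise $\tau a<\tau b<\tau d$. If $f(y_{\tau a,\tau d})>0$, apply closedness of $f$ to this triple. If not, then $f(y_{ad})>0$, and $a=i+1$ or $d=i$. In that case $f'\ge pf$ on both $y_{ab}$ and $y_{bd}$. This proves the claim.

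The $y_k$-coordinate functional is closed, so the $y_k$-row of $A(s)$ is closed. This row is nonzero: the two strands ending at positions $k,k+1$ do not cross, and following them gives a positive entry. By closedness the row is positive on some $y_j$. By (b), $j\notin R(s)$. ∎

## 3. Functionals along normal words

For a functional $\varphi$ on $V$, write

$$\varphi g=\varphi\circ\rho(g),\qquad \varphi_{ij}=\varphi(y_{ij}),\qquad \|\varphi\|=\max|\varphi_{ij}|.$$

Let $e$ be the functional with all coordinates equal to $1$. Let $\mathcal F_m$ consist of the positive multiples of the functionals $eg$, where $g$ is a product of $m$ simple braids. For $m<0$, put $\mathcal F_m=\mathcal F_0$.

By (1), $e\Delta$ is a positive multiple of $e$. Hence every member of $\mathcal F_m$ is a positive multiple of $es_1\cdots s_r$ for a normal word with $r\le m$. Also $\mathcal F_ms^{\pm1}\subseteq\mathcal F_{m+1}$ for simple $s$. The whole setup is symmetric under the reflection $i\mapsto5-i$.

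Consider the following conditions, where $E\geq1$ and $\eta\ge0$:

$$\|\varphi\|\le E\max_k\varphi(y_k),\tag{2}$$

$$\varphi_{ij}\ge-\eta\|\varphi\|\quad\text{for all }i<j.\tag{3}$$

**Lemma 2.** *Suppose (2) holds on $\mathcal F_m$ and $tE^2$ is sufficiently small. Let $s_1\cdots s_r$ be normal and put $\varphi^i=es_1\cdots s_i$. For $1\le i\le r$:*

(a) *If $i\le m+1$, then $\varphi^{i-1}(y_k)\ge\|\varphi^{i-1}\|/E$ for some $k\notin L(s_i)$, and $\|\varphi^{i-1}\|\le KE\|\varphi^i\|$.*

(b) *If $i\le m$, then $\varphi^i(y_k)\ge\|\varphi^i\|/E$ for some $k\notin R(s_i)$.*

*Proof.* The first assertion of (a) implies the second, by Lemma 1(b). It holds for $i=1$ because $s_1\ne\Delta$.

Assume (a) for some $i\le m$. For $k\in R(s_i)$,
$$|\varphi^i(y_k)|=O(t)\|\varphi^{i-1}\|=O(tE)\|\varphi^i\|<\|\varphi^i\|/E.$$
So (2) gives (b) for $i$. Since $L(s_{i+1})\subseteq R(s_i)$, this gives (a) for $i+1$. ∎

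**Lemma 3.** *Suppose (2) and (3) hold on $\mathcal F_m$, and $E^2(\eta+t)$ is sufficiently small. Then they hold on $\mathcal F_{m+1}$ with constants $KE$ and $KE(\eta+t)$.*

*Proof.* Write $\varphi=\psi s$, where $s$ is the last normal factor. Since $\rho(s)=A(s)+O(t)$, every coordinate of $\varphi$ is at least $-K(\eta+t)\|\psi\|$, and $\|\varphi\|\le K\|\psi\|$. By Lemmas 2(a) and 1(c), some $\varphi(y_j)$ is at least $(c/E-K(\eta+t))\|\psi\|$. Both claims follow. ∎

Lemma 3 loses a constant, so we will apply it only a bounded number of times in succession.

Let $I$ be an interval with two or three points. Call a normal word *$I$-adapted* if it is empty, or if its last factor $s_r$ has $k\in R(s_r)$ whenever $\{k,k+1\}\not\subseteq I$.

Call $(\varphi,I)$ and $(\varphi',I')$ *equivalent* if a translation or reflection from $I$ onto $I'$ carries $\varphi|_{V_I}$ to a positive multiple of $\varphi'|_{V_{I'}}$.

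**Lemma 4.** *If $\varphi\in\mathcal F_m$ with $m\ge0$, then $(\varphi,I)$ is equivalent to $(es_1\cdots s_r,I')$ for some $I'$-adapted word with $r\le m+1$.*

*Proof.* Consider pairs $(\gamma,I')$ such that:

* $\gamma$ is a product of $m+1$ simple braids;
* $\Delta_{I'}$ left-divides $\gamma$;
* $(e\gamma^{-1},I')$ is equivalent to $(\varphi,I)$.

Such pairs exist. If $\varphi$ is a positive multiple of $eg$, with $g$ a product of $m$ simple braids, then $(\Delta_Ig^{-1}\Delta^m,I)$ is one, by (1). Choose a pair in which $\gamma$ has the fewest letters.

Suppose $\sigma_k$ left-divides $\gamma$ and $\{k,k+1\}\not\subseteq I'$.

If $\{k,k+1\}$ is disjoint from $I'$, then $\gamma=\sigma_k\Delta_{I'}\gamma'$ with $\gamma'$ positive. Since $\sigma_k$ acts trivially on $V_{I'}$, we can delete it, contradicting minimality.

Otherwise $J=I'\cup\{k,k+1\}$ is an interval, and $\gamma=\Delta_J\gamma'$ with $\gamma'$ positive. Let $I''$ be the reflection of $I'$ in $J$. Then $\Delta_{I''}\gamma'$ is a proper right divisor of $\gamma$. By (1), the pair $(\Delta_{I''}\gamma',I'')$ again contradicts minimality.

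So only generators supported in $I'$ left-divide $\gamma$. In particular $\gamma$ is a normal word of length at most $m+1$. The formula for the inverse of a normal word finishes the proof. ∎

## 4. The main inequalities

Put $C=2/(p^2q)$. For $\alpha,\beta>0$ and $0<\lambda<1/2$, define
$$G(\alpha,\beta)=\alpha+\beta+\sqrt{\alpha\beta},\qquad 
\Theta(\alpha,\beta)=\min\{\alpha^{1-\lambda}\beta^\lambda,\ \alpha^\lambda\beta^{1-\lambda}\}.$$
The two *triples* of a functional $\varphi$ are $(\varphi_{12},\varphi_{23},\varphi_{13})$ and $(\varphi_{23},\varphi_{34},\varphi_{24})$.

**Proposition 5.** *There are $\lambda\in(0,1/2)$, $M\ge1/q$ and $t_0>0$, depending only on $q$, with the following property. For $0<t<t_0$, each triple $(\alpha,\beta,z)$ of each $\varphi\in\bigcup_m\mathcal F_m$ satisfies*

$$\alpha,\beta>0,\qquad -Mt^\lambda\,\Theta(\alpha,\beta)\le z\le C\,G(\alpha,\beta).\tag{$*$}$$

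*Proof.* We choose $\lambda$ small, then $M$ large, then $t_0$ small. Below, $o(1)$ denotes a quantity that tends to zero with $t$ for fixed $q,\lambda,M$, uniformly in the word.

Condition $(*)$ is homogeneous and symmetric in $\alpha,\beta$. By Lemma 4 and reflection, it suffices to prove it for
$$(\alpha,\beta,z)=(\varphi_{12},\varphi_{23},\varphi_{13}),\qquad \varphi=es_1\cdots s_r,$$
where the word is $[1,3]$-adapted. We use induction on $r$. The case $r=0$ is clear, so assume $r\ge1$. Then $3\in R(s_r)$.

### Step 1. Coarse estimates

By induction and Lemma 4, $(*)$ holds for both triples of every member of $\mathcal F_{r-2}$. For small $t$, these triples satisfy $|z|\le3C\max(\alpha,\beta)$.

Let $\psi\in\mathcal F_{r-3}$. We claim that $\psi$ satisfies (2) with a constant $E_0=E_0(q)$, and (3) with $\eta=O(Mt^\lambda)$. This is trivial if $r\le3$, so assume $r>3$.

The triples of $\psi$ bound $|\psi_{13}|$ and $|\psi_{24}|$ by $3C\max_k\psi(y_k)$. The first triple of $\psi\sigma_3$ is
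$$(\psi_{12},\ p\psi_{23}+q\psi_{24},\ p\psi_{13}+q\psi_{14}),$$
and it gives a similar bound for $|\psi_{14}|$. This proves (2).

For (3), only $\psi_{14}$ needs attention. If the normal word of $\psi$ is a power of $\sigma_2$, then $\psi_{14}>0$ by Lemma 1(a). Otherwise write $\psi=\chi s\sigma_2^j$, where $s$ is the last normal factor different from $\sigma_2$.

In a simple braid, the strand starting at position $1$ moves only right and the strand starting at position $4$ moves only left. Hence $A(s)y_{14}$ is zero or a basis vector other than $y_{14}$. Applying $(*)$ to $\chi$ gives
$$\psi_{14}\ge-O(Mt^\lambda)\|\chi\|.$$

It remains to show that $\|\chi\|=O(\|\psi\|)$. Lemma 2(a) gives $\|\chi\|=O(\|\chi s\|)$, which suffices if $j=0$. If $j\ge1$, then $2\in R(s)$, so Lemma 2(b) gives $k\in\{1,3\}$ with $(\chi s)(y_k)\ge\|\chi s\|/E_0$. The vector $A_2^jy_k$ is a convex combination of $y_k$ and one of $y_{13},y_{24}$, with weight at least $p$ on $y_k$. Thus
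$$\psi(y_k)\ge(p/E_0-o(1))\|\chi s\|.$$
This proves the claim.

Now apply Lemma 3 six times. We obtain (2) and (3) on $\mathcal F_{r+3}$, with $E=E(q)$ and $\eta=o(1)$. In particular, **$E$ does not depend on $r$, $\lambda$ or $M$**.

Lemmas 4 and 2(b) then show that every triple $(\alpha',\beta',z')$ of a member of $\mathcal F_{r+2}$ satisfies
$$\alpha',\beta'>0,\qquad |z'|\le E\max(\alpha',\beta').\tag{4}$$
In particular, $\alpha,\beta>0$.

If $(\alpha',\beta',z')$ is the first triple of $\psi\in\mathcal F_r$, then the first triple of $\psi\sigma_2$ is
$$(p\alpha'+qz',\ tq^2\beta',\ \alpha'-tpq\beta').$$
Applying (4) to it gives
$$p\alpha'+qz'>0,\qquad p\alpha'+qz'\ge\alpha'/E-O(t)\|\psi\|.\tag{5}$$
Using $\sigma_1$ instead gives (5) with $\beta'$ in place of $\alpha'$. By reflection, both versions also hold for the second triple.

Finally, direct calculation gives
$$q\,\rho(\sigma_1^{-2})y_{23}=y_{23}-p\,y_{13}+\Big(\frac{p}{tq^2}-\frac{p^2}{q}\Big)y_{12}.$$
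Applying (4) to $\varphi\sigma_1^{-2}$, we obtain
$$pz<\beta+\frac{p\,\alpha}{tq^2}.\tag{6}$$

### Step 2. The end of the word

Read the normal factors from right to left. Skip the factors equal to $\sigma_3$. The next factor, if there is one, ends in $\sigma_3$. If it is $\sigma_2\sigma_3$, continue and skip the factors equal to $\sigma_2$. The next factor, if there is one, then ends in $\sigma_2$.

If we run out of factors during this procedure, the word is $\sigma_2^l\sigma_3^j$. Then $\alpha=1+O(t)$ and $z=1+O(t)$, so $(*)$ holds.

Otherwise $\varphi=\psi g$, where $\psi=es_1\cdots s_i$ with $i<r$, and $g=s_{i+1}\cdots s_r$ has one of two forms, with $j,l\ge1$:

* $g=w\sigma_3^j$, where $s_{i+1}=w\sigma_3$, $3\notin R(w)$ and $w\ne1,\sigma_2$;
* $g=w\sigma_2^{l+1}\sigma_3^j$, where $s_{i+1}=w\sigma_2$, $2\notin R(w)$ and $w\ne1$.

Put $N=\|\psi\|$ and
$$a=A(g)y_{12},\qquad b=A(g)y_{23},\qquad x=A(g)y_{13}.$$
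By Lemma 1(a),
$$\alpha=\psi(a)+O(tN),\qquad\beta=\psi(b)+O(tN),\qquad z=\psi(x)+O(tN).\tag{7}$$

Define $\theta_0=0$ and $\theta_{h+1}=q(1-\theta_h)$. These numbers describe the powers of each $A_k$. For example, $A_3^hy_{13}=(1-\theta_h)y_{13}+\theta_hy_{14}$. We have $pq\le\theta_h\le q$ for $h\ge1$, and $\theta_h\le q(1-pq)$ for $h\ge2$. Write
$$\theta=\theta_j,\quad\kappa=\theta_l,\quad\bar\theta=1-\theta,\quad\bar\kappa=1-\kappa,\quad v=py_{13}+qy_{14}.$$

We claim that
$$cN\le\alpha+\beta\le KN.\tag{8}$$
The upper bound is clear. For the lower bound, consider the vector $A(s_{i+2}\cdots s_r)(y_{12}+y_{23})$. In the first form, its $y_1$- and $y_2$-coefficients are at least $p$. In the second form, its $y_1$- and $y_3$-coefficients are at least $p^2q$. By Lemma 1(c), the $y_k$-coefficient of $a+b$ is therefore at least $c$ for every $k\notin L(s_{i+1})$. Now (8) follows from Lemma 2(a), (3) and (7).

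In the first form, either $w=\sigma_1\sigma_2$, or $w$ has right divisor $\sigma_1$ or $\sigma_3\sigma_2$. In the second form, $w$ has right divisor $\sigma_1$ or $\sigma_3$. Thus $g=w'g_0$, where $w'$ is simple and $g_0$ appears in the following table, with $w'=1$ in row 3.

| Row | $g_0$ | $A(g_0)y_{12}$ | $A(g_0)y_{23}$ | $A(g_0)y_{13}$ |
|---|---|---|---|---|
| 1 | $\sigma_1\sigma_3^j$ | $0$ | $\bar\theta(qy_{13}+py_{23})+\theta(qy_{14}+py_{24})$ | $\bar\theta y_{23}+\theta y_{24}$ |
| 2 | $\sigma_3\sigma_2\sigma_3^j$ | $py_{12}+qv$ | $0$ | $\bar\theta y_{12}+\theta y_{13}$ |
| 3 | $\sigma_1\sigma_2\sigma_3^j$ | $qy_{23}$ | $\theta y_{34}$ | $\theta y_{24}$ |
| 4 | $\sigma_1\sigma_2^{l+1}\sigma_3^j$ | $q\bar\kappa y_{23}$ | $\theta\bar\kappa y_{34}+\theta\kappa(qy_{14}+py_{24})$ | $\bar\theta\kappa y_{23}+\theta y_{24}$ |
| 5 | $\sigma_3\sigma_2^{l+1}\sigma_3^j$ | $(1-q\bar\kappa)y_{12}+q\bar\kappa v$ | $\theta\kappa y_{23}$ | $\bar\theta\bar\kappa y_{12}+\bar\theta\kappa v+\theta y_{13}$ |

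In row 3 we have $L(s_{i+1})=\{1\}$, so the word of $\psi$ is $[2,4]$-adapted. By induction and reflection, its second triple $(\alpha',\beta',z')$ satisfies $(*)$.

If $j=1$ in row 3, then $g=\Delta\Delta_{[1,3]}^{-1}$. By (1), $(\alpha,\beta,z)=q(\alpha',\beta',z')$ exactly, and we are done. So in row 3 we may assume $j\geq2$. Put $\mu=\theta/q\le1-pq$. The identity $\rho(g)y_{12}=qy_{23}$ is still exact, so
$$\theta\alpha'=\mu\alpha,\qquad\theta\beta'=\beta+O(tN),\qquad\theta z'=z+O(tN).\tag{9}$$

### Step 3. The upper bound

In rows 1, 2, 4 and 5, the last vector is coordinatewise at most $1/(p^2q)$ times the sum of the other two. The nonnegative matrix $A(w')$ preserves this inequality, so $x\le\frac C2(a+b)$. By (3), (7) and (8),
$$z\le\tfrac C2(\alpha+\beta)+o(1)N\le C\,G(\alpha,\beta).$$

In row 3, induction and (9) give
$$z\le C\,G(\mu\alpha,\theta\beta')+O(tN).$$

If $\beta\le\alpha$, then $\alpha\ge cN$ by (8), and
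$$G(\mu\alpha,\theta\beta')\le G(\alpha,\beta)-(1-\mu)\alpha+O(\sqrt t\,N).$$
The upper bound follows for small $t$.

If $\beta>\alpha$, then $\beta\ge cN$, so $\theta\beta'=(1+O(t))\beta$. Hence
$$G(\mu\alpha,\theta\beta')\le G(\alpha,\beta)-(1-\sqrt\mu)\sqrt{\alpha\beta}+O(tN).$$
We may assume $z>C\beta\ge2\beta/p$, since otherwise there is nothing to prove. Then (6) gives $\alpha\ge ct\beta$. Thus $\sqrt{\alpha\beta}\ge c\sqrt t\,N$, which absorbs the errors $O(tN)$ for small $t$. The upper bound follows again.

### Step 4. The lower bound

Suppose, for a contradiction, that
$$\zeta:=-z>Mt^\lambda\Theta(\alpha,\beta).\tag{10}$$
By (5), $\min(\alpha,\beta)\ge q\zeta$. Substituting this in (10) gives
$$\zeta\ge(Mq)^{1/\lambda}\,t\max(\alpha,\beta)\ge Mq\,t\max(\alpha,\beta).$$
By (8), it follows that
$$tN=O(1/M)\cdot\min(\zeta,\alpha,\beta).\tag{11}$$
So an error $O(tN)$ is a relative error $O(1/M)$ in each of $\zeta,\alpha,\beta$.

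**Case 1: rows 1 and 2, or rows 4 and 5 with $w'\neq1$.**

We show that $x$ is a nonnegative combination, with bounded coefficients, of vectors $A(uu')y_k$ with $u,u'$ simple.

In rows 1 and 2, the last entries of the table are, respectively,
$$(1-\theta/q)y_{23}+(\theta/q)A_3y_{23},\qquad(1-\theta/q)y_{12}+(\theta/q)A_2y_{12}.$$

In rows 4 and 5 with $w'\ne1$, the braid $w$ has right divisor $\sigma_2\sigma_1$, $\sigma_3\sigma_1$ or $\sigma_2\sigma_3$. After applying $\sigma_2^{l+1}\sigma_3^j$ and then this divisor, the image of $y_{13}$ under $A$ is, respectively,
$$\theta y_{34},\qquad \theta y_{23}+\bar\theta\kappa A_3y_{23},\qquad
\theta y_{12}+\bar\theta\big((1-\kappa/q)A_2y_{12}+(\kappa/q)A_3A_2y_{12}\big).$$

Applying the rest of $w$ gives the required form of $x$. Each $(\psi uu')(y_k)$ is positive by (4). Hence $z\ge-O(tN)$, which contradicts (11) for large $M$.

**Case 2: row 3.**

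Induction, (9) and (11) give
$$\zeta\le(1+O(1/M))\,Mt^\lambda\Theta(\mu\alpha,\beta)\le(1+O(1/M))(1-pq)^\lambda Mt^\lambda\Theta(\alpha,\beta).$$
This contradicts (10) once $M$ is large in terms of $\lambda$.

**Case 3: rows 4 and 5 with $w'=1$.**

In row 4, the word of $\psi$ is $[2,4]$-adapted. Let $(\alpha',\beta_1,z_1)$ be its second triple.

In row 5, the words $s_1\cdots s_i$ and $s_1\cdots s_i\sigma_3$ are normal and $[1,3]$-adapted. Both have length less than $r$, because $g$ has at least two factors. Their first triples have the same first entry $\alpha'=\psi_{12}$. Call them $(\alpha',\beta_1,z_1)$ and $(\alpha',\beta_2,z_2)$. Thus $z_1=\psi_{13}$ and $z_2=\psi(v)$.

In either row, let $\nu\ge0$ be least such that all the $z_h$ satisfy $z_h\ge-\nu\alpha'$. Put $d=p/q-\nu$. By (5) and the induction hypothesis,
$$d>0,\qquad d\alpha'\ge c\alpha'-O(tN),\qquad \nu\le M(KtN/\alpha')^\lambda.\tag{12}$$

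We claim that, with $\omega=q\bar\kappa$ in row 4 and $\omega=\kappa$ in row 5,
$$\zeta\le(\omega\nu-cd)\alpha'+O(tN),\qquad \omega\alpha'-O(tN)\le\alpha\le K(\alpha'+tN).\tag{13}$$

In row 4, we have $\alpha=q\bar\kappa\alpha'+O(tN)$. Since $\bar\theta\ge\theta p/q$,
$$\psi(x)/\alpha'\ge\bar\theta\kappa-\theta\nu\ge\theta\kappa d-\theta\bar\kappa\nu\ge\theta\kappa d-q\bar\kappa\nu.$$
This gives (13).

In row 5, the inequalities $\bar\theta\ge p$ and $q(1+\nu)\le1$ give
$$\psi(x)/\alpha'\ge\bar\theta\bar\kappa(1+\nu)-\nu\ge q\bar\kappa d-\kappa\nu,
\qquad \psi(a)/\alpha'\ge1-q\bar\kappa(1+\nu)\ge\kappa.$$
Moreover, $z<0$ and $z_1\ge-(p/q)\alpha'$ force $z_2\le K(\alpha'+tN)$. This gives the upper bound for $\alpha$ and completes the proof of (13).

Combining (11), (12) and (13), we get
$$(1-O(1/M))\,\zeta\le(\omega\nu-c)\alpha'.\tag{14}$$
For large $M$ the left side is positive, so $\nu\ge c$. The last inequality of (12) then gives $\alpha'=o(1)N$, and (13) gives $\alpha=o(1)N$. By (8), for small $t$ we have $\beta\ge cN$ and $\beta>\alpha$. In particular,
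$$\Theta(\alpha,\beta)=\alpha^{1-\lambda}\beta^\lambda.$$

Since $\omega\nu\le p/q$, the right side of (14) is at most $(1-c_1)\omega\nu\alpha'$ for some $c_1=c_1(q)\in(0,1)$. By (12) and $\omega\le1$,
$$\omega\nu\alpha'\le Mt^\lambda(\omega\alpha')^{1-\lambda}(KN)^\lambda.$$
Also $\omega\alpha'\le(1+O(1/M))\alpha$ by (11) and (13), and $N=O(\beta)$. Therefore, for some $K_1=K_1(q)$,
$$\zeta\le(1+O(1/M))\,(1-c_1)K_1^\lambda\;Mt^\lambda\Theta(\alpha,\beta).$$
Choose $\lambda$ so that $(1-c_1)K_1^\lambda<1$. For large $M$, this contradicts (10).

All requirements on $\lambda$, $M$ and $t_0$ are independent of $r$ and can be met in that order. The induction is complete. ∎

## 5. Proofs of the theorems

**Proof of Theorem B.** Let $t$ be small enough for Proposition 5. As in Step 1, condition (2) holds on every $\mathcal F_m$ with the same constant $E_0(q)$. By Lemma 2(a), there is $c=c(q)>0$ such that
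$$\|es_1\cdots s_r\|\ge c^r$$
for every normal word.

Define $\bar\rho(\sigma_k)=(tq^4)^{-1/6}\rho(\sigma_k)\in SL_6(\mathbb R)$. By (1), $\bar\rho(\Delta)$ is a permutation matrix of order two. Hence $\bar\rho$ factors through $B_4/Z$.

Every element of $B_4/Z$ is represented by $g=\Delta^\epsilon s_1\cdots s_r$, with $\epsilon\in\{0,1\}$ and $s_1\cdots s_r$ normal. Each $s_i$ has at least one letter. Decrease $t_0$ so that $ct_0^{-1/6}\ge2$. In the operator norm on functionals,
$$\|\bar\rho(g)\|\ge(ct^{-1/6})^r\ge2^r.$$

If $\bar\rho(g)=1$, this forces $r=0$, and then $\epsilon=0$. So $\bar\rho$ is faithful on $B_4/Z$. The word length of $g$ is at most $6(r+1)$, so $\log\|\bar\rho(g)\|$ grows at least linearly in word length. Hence $\bar\rho$ has discrete image and is a quasi-isometric embedding.

Finally, suppose $\rho(g)=1$ for some $g\in B_4$. Taking determinants shows that $g$ has exponent sum zero. Then $\bar\rho(g)=1$, so $g\in\langle\Delta^2\rangle$. Its exponent sum being zero, $g=1$. ∎

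**Proof of Theorem A.** Let $D\ge2$ be square-free, and choose positive integers $X,Y$ with $X^2-DY^2=1$. Then $u=X-Y\sqrt D$ lies in $(0,1)$ and is a unit of norm one in $\mathbb Z[\sqrt D]$. Put
$$q=u,\qquad t=u^{6k-4},$$
with $k$ so large that $t<t_0(u)$. Then $(tq^4)^{1/6}=u^k$ is also a unit.

The matrices $\rho(\sigma_i)$ and $\bar\rho(\sigma_i)$ have entries in $\mathbb Z[\sqrt D]$, and their determinants are $u^{6k}$ and $1$. Theorem B therefore gives embeddings
$$B_4\hookrightarrow GL_6(\mathbb Z[\sqrt D]),\qquad B_4/Z\hookrightarrow SL_6(\mathbb Z[\sqrt D]).$$
Identify $\mathbb Z[\sqrt D]^6$ with $\mathbb Z^{12}$. All the determinants have norm one, so both groups embed in $SL_{12}(\mathbb Z)$.

The group $B_4/Z$ has index two in $\mathrm{Aut}(F_2)$ by [DFG]. It also has index five in the mapping class group of the five-punctured sphere, as the stabilizer of a puncture. Inducing the representation gives faithful integral representations of dimensions $24$ and $60$. The last assertion follows from [FP]. ∎
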